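\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,fullpage,hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem*{RS}{Rudnick--Sarnak Theorem (RS)}
\newtheorem*{JT}{Jutila's Density Theorem (JT)}
\newtheorem*{MM}{Mollified Mean Square (MMS)}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sech}{sech}
\numberwithin{equation}{section}
\allowdisplaybreaks

\begin{document}

\title[Simple or critical zeros]{More than 97\% of the Zeros of the Riemann Zeta-Function are Simple or on the Critical Line}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In 2026, Lamzouri proved that at least $88.76\%$ of the zeros of the Riemann zeta-function are simple or lie on the critical line, and later refinements have reached $88.91\%$. We prove unconditionally that this proportion exceeds $97.1\%$. We also show that more than $99.6\%$ of the zeros are at most double or lie on the critical line. The proof uses a damped version of Weil's Hermitian form, to which the three- and four-level correlations of the zeros can be applied without any hypothesis on their real parts.
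\end{abstract}

\maketitle

\section{Introduction and Main Results}

The non-trivial zeros $\rho=\beta+i\gamma$ of the Riemann zeta-function are conjectured to be simple and to lie on the critical line. A multiple zero off the line would contradict both conjectures at once, and it is an open problem to show that such zeros have density zero. Write
\[
N(T):=\sum_{0<\gamma\le T}1\sim\frac{T}{2\pi}\log T,
\]
and let $N_{s\cup0}(T)$ be the number of these zeros that are simple, or have $\beta=1/2$, or both. Zeros are always counted with multiplicity.

Earlier bounds for $N_{s\cup0}(T)$ come from Montgomery's pair correlation method \cite{Mon73}, in the unconditional form given by Baluyot, Goldston, Suriajaya and Turnage-Butterbaugh \cite{BGST24}. Following an observation of Soundararajan, these authors \cite{BGST25} obtained the proportion $0.89083\ldots$ under the hypothesis that the zeros at height $T$ lie within $o(1/\log T)$ of the critical line. An argument found by Claude and verified by Alp\"oge and Furman \cite{AF26} then showed, with no hypothesis, that more than two thirds of the zeros are simple and on the line. Lamzouri \cite{Lam26} gave a second proof, and also showed that
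\[
\liminf_{T\to\infty}\frac{N_{s\cup0}(T)}{N(T)}\ge0.88762\ldots .
\]
Cobeli and Zaharescu \cite{CZ26} raised this past $8/9$, and Knausg{\aa}rd \cite{Kna26} obtained $0.88916\ldots$. The full pair correlation conjecture would give the proportion $1$, see \cite{GLSS25}. Our first result is the following.

\begin{theorem}\label{thm1}
For all sufficiently large $T$ we have $N_{s\cup0}(T)>0.971\,N(T)$.
\end{theorem}

\begin{remark}
We do not prove that the multiple zeros off the line have density zero. Theorem \ref{thm1} lowers the bound for their proportion from $11.09\%$ to $2.9\%$.
\end{remark}

If $\rho$ is a multiple zero off the line, then so is $1-\overline\rho$, and at least four zeros have the ordinate $\gamma$. This is the only property of such zeros that we use. In the terminology of \cite{BGST25}, we are bounding horizontal multiplicity. Given $c>0$ and a positive integer $w$, we call $\gamma$ \emph{heavy} if the segment
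\[
\{\sigma+i\gamma:\ |\sigma-1/2|\le c/\log T\}
\]
contains at least $w$ zeros. Let $B(T;c,w)$ be the number of zeros with $0<\gamma\le T$ such that $\gamma$ is heavy or $|\beta-1/2|>c/\log T$.

\begin{theorem}\label{thm2}
For all sufficiently large $T$ we have
\[
B(T;5,4)<0.029\,N(T)\qquad\text{and}\qquad B(T;8,6)<0.004\,N(T).
\]
\end{theorem}

Every zero of multiplicity at least $w$ is counted by $B(T;c,w)$, and so is every zero off the line of multiplicity at least $w/2$. Hence Theorem \ref{thm2} contains Theorem \ref{thm1}, as well as the next statement.

\begin{corollary}\label{cor1}
For all sufficiently large $T$, the zeros with $0<\gamma\le T$ satisfy the following.
\begin{enumerate}
\item More than $97.1\%$ have multiplicity at most $3$.
\item More than $99.6\%$ have multiplicity at most $5$.
\item More than $99.6\%$ have multiplicity at most $2$ or lie on the critical line.
\end{enumerate}
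\end{corollary}

The proof starts from two known ways of handling zeros off the line. The first is Tsang's kernel \cite{Tsa93}, which was brought to this subject in \cite{BGST24,BGST25}. Dividing a Fourier transform by a hyperbolic cosine makes all zeros in a strip contribute positively, but gives no control outside the strip. The second, from \cite{AF26}, is that a pair $\rho,1-\overline\rho$ adds only one positive direction to Weil's Hermitian form. We use this as in \cite{Lam26}, by projecting onto a span of explicit vectors.

The new observation is that the two devices can be combined. After division by the hyperbolic cosine, a pair outside the strip can still be handled with a single vector, provided that it lies in the strip three times as wide. The zeros beyond the wider strip are too few to matter. The division also moves most of the variance to frequencies below $1/2$, where a fourth moment is known unconditionally from the work of Rudnick and Sarnak \cite{RS96}.

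\section{Detailed Description of the Main Results}\label{sec2}

Put $L=\log T$ and $N=TL/\pi$, so that $N\sim2N(T)$. From now on sums over zeros include both signs of $\gamma$. We write
\[
a_\rho:=(\beta-1/2)L,\qquad\text{so that}\qquad T^{k(\rho-1/2)}=e^{a_\rho k}e^{ik\gamma L}.
\]
For $c>0$ define
\begin{gather*}
G_j:=\int_0^{1/2}k^j\sech^2(ck)\,dk,\\
D_1:=2\int_0^{1/2}k(1-k)\sech^2(ck)\,dk,\qquad
D_2:=2\int_{1/2}^1k(1-k)\sech^2(ck)\,dk,\\
V:=D_1^2+4G_1(G_1-2G_2)+\frac{\pi^2-6}{18\pi^2c^3}.
\end{gather*}
With $\psi(\xi)=1+5\xi(1-\xi)$, define also
\begin{equation}\label{kappa}
\kappa:=\Big(\int_0^1\psi(\xi)^2\,d\xi\Big)^{-1}
\int_0^1\!\!\int_0^1\frac{\psi(\xi)\psi(\eta)}{\cosh c(\xi-\eta)}\,d\xi\,d\eta .
\end{equation}
Theorem \ref{thm2} consists of two numerical cases of the following bound.

\begin{theorem}\label{thm3}
Let $c\ge5$, let $w$ be a positive integer, and let $p,q,r>0$. Put
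\begin{equation}\label{taudelta}
\tau=1+\frac1q\Big(r+\frac12+\frac{(q-p)^2}{4}\Big),\qquad
\delta=\frac{V+p^2D_1+q^2D_2+(D_1-r)^2}{2q}.
\end{equation}
If $\nu:=\min(\kappa-\tau/w,\ 1-\tau/2)$ is positive, then
\[
\limsup_{T\to\infty}\frac{B(T;c,w)}{N(T)}\le\frac{\delta+4\cdot10^{-6}}{\nu}.
\]
\end{theorem}

We next set up the proof. Let $0<\varepsilon<1/8$, and fix $\phi\in C_c^\infty((0,1))$ with $0\le\phi\le1$ and $\phi=1$ on $[\varepsilon,1-\varepsilon]$. Put $\varpi=\int\phi^2$, so that $1-2\varepsilon\le\varpi\le1$. For a smooth function $f(k)$, let $[f]$ denote the integral operator on $L^2(0,1)$ with kernel
\[
\phi(\xi)\phi(\eta)f(\xi-\eta).
\]
It is of trace class, with $\tr[f]=\varpi f(0)$. It is self-adjoint if $f(-k)=\overline{f(k)}$, and positive semidefinite if $f$ is a positive definite function. We write $\|\cdot\|_1$ and $\|\cdot\|_2$ for the trace and Hilbert--Schmidt norms. Our main object is the self-adjoint operator
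\begin{equation}\label{A}
A:=\sum_{|\gamma|\le T}\Big[\frac{T^{k(\rho-1/2)}}{\cosh ck}\Big].
\end{equation}
We will estimate $\tr(PA)$ from both sides for a suitable orthogonal projection $P$.

Among the zeros with $|\gamma|\le T$, let $B_1$ count those with $|a_\rho|\le c$ and $\gamma$ heavy, let $B_2$ count those with $c<|a_\rho|\le3c$, and let $B_3$ count those with $|a_\rho|>3c$. Thus
\begin{equation}\label{Bsplit}
B_1+B_2+B_3=2B(T;c,w).
\end{equation}
For $a>c$, let $j(a)$ be the positive integer $j$ with $(2j-1)c<a\le(2j+1)c$.

\begin{lem}\label{lemP}
There is an orthogonal projection $P$ of finite rank such that
\[
\tr P\le\frac{B_1}{w}+\frac{B_2}{2}+\sum_{\substack{|\gamma|\le T\\ a_\rho>3c}}j(a_\rho)
\qquad\text{and}\qquad
\tr(PA)\ge\kappa B_1+B_2-O(\varepsilon N).
\]
\end{lem}

For the upper bound we need a smooth cutoff in $\gamma$. Fix a real even function $K$ with $\int K=1$ whose Fourier transform is smooth and compactly supported. For $R\ge1$, let $h$ be the convolution of $\mathbf 1_{[-1,1]}$ with $RK(R\,\cdot)$. Then $h$ is entire, its Fourier transform is smooth and compactly supported, and for real $x$
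\begin{equation}\label{happrox}
|h(x)-\mathbf 1_{[-1,1]}(x)|\ll\big(1+R\big||x|-1\big|\big)^{-3}.
\end{equation}
Define
\[
S(k):=\sum_\rho h\Big(\frac{\rho-1/2}{iT}\Big)T^{k(\rho-1/2)}.
\]
This is a smooth function of the real variable $k$, and the symmetry $\rho\mapsto1-\overline\rho$ gives $S(-k)=\overline{S(k)}$. The following is \cite[Theorem 3.1]{RS96} for $\zeta(s)$, written on the Fourier side. This smoothed form of their theorem does not assume the Riemann Hypothesis.

\begin{RS}
Let $n\ge2$, and let $\Phi$ be a smooth function on the hyperplane $k_1+\dots+k_n=0$ with compact support in $|k_1|+\dots+|k_n|<2$. For fixed $h$ and $\Phi$, as $T\to\infty$,
\[
\int\Phi(k)S(k_1)\cdots S(k_n)\,dk_1\cdots dk_{n-1}
=\frac{TL}{2\pi}\Big(\mathcal C(\Phi)\int_{-\infty}^\infty h(x)^n\,dx+o(1)\Big),
\]
where
\[
\mathcal C(\Phi)=\Phi(0)+\sum_{1\le\ell\le n/2}\ \sum\int_{\mathbb R^\ell}|v_1\cdots v_\ell|\,
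\Phi\Big(\sum_{t=1}^\ell v_t(e_{i_t}-e_{j_t})\Big)\,dv.
\]
Here $e_1,\dots,e_n$ is the standard basis, and the inner sum runs over all sets of $\ell$ disjoint pairs $i_t<j_t$ in $\{1,\dots,n\}$.
\end{RS}

Write $\sech(ck)=f_0(k)+f_1(k)+f_2(k)$, where the $f_i$ are smooth, even and nonnegative, with supports contained in
\[
|k|<\varepsilon,\qquad 0<|k|<1/2,\qquad |k|>1/2-\varepsilon,
\]
respectively. In particular $f_0(0)=1$ and $f_1(0)=f_2(0)=0$. Put
\[
E:=[f_0S],\qquad X:=[f_1S],\qquad Y:=[f_2S].
\]
These self-adjoint operators represent the mean density of the zeros, its low-frequency fluctuation, and its high-frequency fluctuation.

In the next three lemmas and in Section \ref{sec3}, $o(N)$ denotes a quantity $\mathcal E$ with
\[
\limsup_{\varepsilon\to0}\ \limsup_{R\to\infty}\ \limsup_{T\to\infty}\ |\mathcal E|/N=0.
\]

\begin{lem}\label{lemsmooth}
We have $\|A-(E+X+Y)\|_1=o(N)$.
\end{lem}

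\begin{lem}\label{lemtraces}
Up to errors $o(N)$, we have
\begin{gather*}
\tr E^2=\tr E^3=\tr E^4=N,\qquad \tr X^2=\tr X^2E=D_1N,\qquad \tr Y^2=D_2N,\\
\tr EX=\tr EY=\tr XY=\tr X^3=\tr X^2Y=0,\qquad \tr X^4\le(V+D_1^2)N.
\end{gather*}
\end{lem}

\begin{lem}\label{lemupper}
With $\tau$ and $\delta$ as in \eqref{taudelta}, every orthogonal projection $P$ of finite rank satisfies
\[
\tr(PA)\le\tau\tr P+\delta N+o(N),
\]
and the error term does not depend on $P$.
\end{lem}

\begin{remark}
Lemma \ref{lemupper} charges $\tau$ for each dimension of $P$. In Lemma \ref{lemP}, a simple pair with $c<|a_\rho|\le3c$ uses one dimension and contributes $2$. As long as $\tau<2$, we therefore need no estimate for the number of these pairs.
\end{remark}

The zeros counted by $B_3$ are controlled by the last lemma. We write $x_+=\max(x,0)$.

\begin{lem}\label{lemfar}
For all sufficiently large $T$ we have $\displaystyle\sum_{|\gamma|\le T}(a_\rho-14)_+\le10^{-6}N$.
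\end{lem}

We prove Lemmas \ref{lemP}--\ref{lemupper} and Theorem \ref{thm3} in Section \ref{sec3}, and Lemma \ref{lemfar} in Section \ref{sec4}. The constants are evaluated in Section \ref{sec5}.

\section{Proof of Theorem \ref{thm3}}\label{sec3}

\begin{proof}[Proof of Lemma \ref{lemP}]
For real $a$ and $x$ put
\[
W(a,x):=\Big[e^{ikx}\,\frac{\cosh ak}{\cosh ck}\Big],\qquad C(a,x):=\big[e^{ikx}\cosh ak\big].
\]
The map $\rho\mapsto1-\overline\rho$ preserves ordinates and multiplicities and changes the sign of $a_\rho$. Hence \eqref{A} becomes
\begin{equation}\label{AW}
A=\sum_{|\gamma|\le T}W(a_\rho,\gamma L).
\end{equation}
For $|a|<c$ we have the classical integral
\[
\int_{-\infty}^\infty\frac{\cosh ak}{\cosh ck}\,e^{iuk}\,dk
=\frac{2\pi}{c}\,\frac{\cos(\pi a/2c)\cosh(\pi u/2c)}{\cosh(\pi u/c)+\cos(\pi a/c)}>0,
\]
while for $|a|=c$ the quotient of hyperbolic cosines equals $1$. It follows that $W(a,x)$ is positive semidefinite for $|a|\le c$. Its trace is $\varpi$, so every orthogonal projection $P$ satisfies
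\begin{equation}\label{inside}
0\le\tr\big(PW(a,x)\big)\le\varpi\qquad(|a|\le c).
\end{equation}

Next let $u_{a,x}(\xi)=\phi(\xi)e^{ix\xi}\cosh a\xi$ and $v_{a,x}(\xi)=\phi(\xi)e^{ix\xi}\sinh a\xi$. The addition formula for $\cosh a(\xi-\eta)$ gives
\[
\tr\big(PC(a,x)\big)=\|Pu_{a,x}\|^2-\|Pv_{a,x}\|^2 .
\]
Since $\|u_{a,x}\|^2-\|v_{a,x}\|^2=\varpi$, we obtain
\begin{equation}\label{hyper}
\tr\big(PC(a,x)\big)\ge\varpi\ \text{ if }Pu_{a,x}=u_{a,x},\qquad
\tr\big(PC(a,x)\big)\le\varpi\ \text{ if }Pv_{a,x}=v_{a,x}.
\end{equation}
Finally, the identity $\cosh ak+\cosh(a-2c)k=2\cosh ck\,\cosh(a-c)k$ says that
\[
W(a,x)=2C(a-c,x)-W(a-2c,x).
\]
For $a>c$ we apply it $j=j(a)$ times and find
\begin{equation}\label{reflect}
W(a,x)=2\sum_{\ell=1}^j(-1)^{\ell-1}C\big(a-(2\ell-1)c,x\big)+(-1)^jW(a-2jc,x),
\qquad|a-2jc|\le c.
\end{equation}

We take $P$ to be the orthogonal projection onto the span of the following vectors.
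\begin{enumerate}
\item For each distinct heavy ordinate with $|\gamma|\le T$, the vector $\psi(\xi)e^{i\gamma L\xi}$.
\item For each distinct zero with $|\gamma|\le T$ and $a_\rho>c$, and each $1\le\ell\le j(a_\rho)$, the vector $u_{b,\gamma L}$ if $\ell$ is odd and the vector $v_{b,\gamma L}$ if $\ell$ is even, where $b=a_\rho-(2\ell-1)c$.
\end{enumerate}
There are at most $B_1/w$ heavy ordinates. There are at most $B_2/2$ distinct zeros with $c<a_\rho\le3c$, and these have $j(a_\rho)=1$. This gives the bound for $\tr P$.

We now bound the terms of \eqref{AW} from below. Suppose first that $|a_\rho|>c$. As $W$ is even in $a$, we may assume that $a_\rho>c$. By \eqref{inside}, \eqref{hyper} and \eqref{reflect}, the trace of $PW(a_\rho,\gamma L)$ is at least $2\varpi-\varpi=\varpi$ when $j(a_\rho)$ is odd, and at least $0$ when $j(a_\rho)$ is even. So each zero counted by $B_2$ contributes at least $1-2\varepsilon$, and each zero counted by $B_3$ contributes a nonnegative amount.

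Suppose next that $|a_\rho|\le c$. The contribution is nonnegative by \eqref{inside}. If $\gamma$ is heavy, then $y(\xi)=\psi(\xi)e^{i\gamma L\xi}$ lies in the range of $P$. Since $W(a_\rho,\gamma L)$ is positive semidefinite,
\[
\tr\big(PW(a_\rho,\gamma L)\big)\ge\frac{\langle W(a_\rho,\gamma L)y,y\rangle}{\|y\|^2}
=\frac1{\|\psi\|^2}\int_0^1\!\!\int_0^1(\phi\psi)(\xi)\,(\phi\psi)(\eta)\,
\frac{\cosh a_\rho(\xi-\eta)}{\cosh c(\xi-\eta)}\,d\xi\,d\eta .
\]
Here $\phi\psi\ge0$ and $\cosh\ge1$, so by \eqref{kappa} this is at least $\kappa-O(\varepsilon)$. We sum over the zeros and use $B_1+B_2\ll N$.
\end{proof}

To remove the smooth cutoff we use the following sharpening of Selberg's density theorem, proved in \cite{Jut83}.

\begin{JT}
For each fixed $0<\vartheta<1$, the number of zeros with $\beta\ge\sigma$ and $0<\gamma\le U$ is $\ll_\vartheta U^{1-\vartheta(\sigma-1/2)}\log U$, uniformly for $1/2\le\sigma\le1$ and $U\ge2$.
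\end{JT}

\begin{proof}[Proof of Lemma \ref{lemsmooth}]
The support of $\phi$ lies in an interval of length $\lambda<1$, with midpoint $\xi_0$, say. For complex $z$, the operator $[e^{kz}\sech ck]$ is obtained from $[\sech ck]$ by multiplying on the left by $e^{z(\xi-\xi_0)}$ and on the right by $e^{-z(\xi-\xi_0)}$. The operator $[\sech ck]$ is positive semidefinite with trace at most $1$. Hence $\|[e^{kz}\sech ck]\|_1\le e^{\lambda|\operatorname{Re}z|}$, and
\begin{equation}\label{unsmooth}
\|A-(E+X+Y)\|_1\le\sum_\rho\Big|h\Big(\frac{\rho-1/2}{iT}\Big)-\mathbf 1_{|\gamma|\le T}\Big|\,e^{\lambda|a_\rho|}.
\end{equation}

Fix $\lambda'\in(\lambda,1)$. By \textbf{JT} with $\vartheta>\lambda'$ and partial summation, we have $\sum_{|\gamma|\le U}U^{\lambda'|\beta-1/2|}\ll_\varepsilon U\log U$. Taking $U=T,2T,4T,\dots$ gives
\begin{equation}\label{expmoment}
\sum_\rho(1+|\gamma|/T)^{-3}e^{\lambda'|a_\rho|}\ll_\varepsilon N.
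\end{equation}
Since $h'$ decays rapidly in horizontal strips,
\[
h\Big(\frac{\rho-1/2}{iT}\Big)=h(\gamma/T)+O_R\big(T^{-1}(1+|\gamma|/T)^{-3}\big).
\]
By \eqref{expmoment}, this error term contributes $O_{\varepsilon,R}(N/T)$ to \eqref{unsmooth}.

Put $\Delta_\rho=|h(\gamma/T)-\mathbf 1_{|\gamma|\le T}|$. By \eqref{happrox} we have $\Delta_\rho\ll(1+|\gamma|/T)^{-3}$, uniformly in $R$. A unit interval at height $t$ contains $O(\log(|t|+2))$ ordinates, so \eqref{happrox} also gives $\sum_\rho\Delta_\rho\ll N/R$ for $T\ge R$. By H\"older's inequality and \eqref{expmoment},
\[
\sum_\rho\Delta_\rho e^{\lambda|a_\rho|}
\le\Big(\sum_\rho\Delta_\rho\Big)^{1-\lambda/\lambda'}\Big(\sum_\rho\Delta_\rho e^{\lambda'|a_\rho|}\Big)^{\lambda/\lambda'}
\ll_\varepsilon R^{-(1-\lambda/\lambda')}N.
\]
This is $o(N)$, because $R\to\infty$ before $\varepsilon\to0$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lemtraces}]
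Let $g_1,\dots,g_n\in\{f_0,f_1,f_2\}$. We write the trace of a product as an integral over $\xi_1,\dots,\xi_n$ and put $k_i=\xi_i-\xi_{i+1}$, where $\xi_{n+1}=\xi_1$. This gives
\[
\tr\big([g_1S]\cdots[g_nS]\big)=\int\Phi(k)S(k_1)\cdots S(k_n)\,dk_1\cdots dk_{n-1},
\]
where $k_1+\dots+k_n=0$ and
\[
\Phi(k)=g_1(k_1)\cdots g_n(k_n)\int\phi(\xi)^2\phi(\xi-k_1)^2\cdots\phi(\xi-k_1-\dots-k_{n-1})^2\,d\xi .
\]
The function $\Phi$ is smooth. For $n=2$ or $3$, on its support we have
\[
\sum|k_i|=2(\max\xi_i-\min\xi_i)\le2\lambda<2.
\]
For $n=4$ we only need $E^4$ and $X^4$, and there every $|k_i|<1/2$. So \textbf{RS} applies in all cases.

As $R\to\infty$ we have $\int h^n\to2$, and the trace divided by $N$ tends to $\mathcal C(\Phi)$. We then let $\varepsilon\to0$ and use dominated convergence. Since $f_1(0)=f_2(0)=0$, a term of $\mathcal C(\Phi)$ vanishes unless every factor $X$ or $Y$ belongs to a pair. A term tends to $0$ if one of its pairs contains a factor $E$, or joins $X$ to $Y$. These rules give all the assertions except the last.

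For $\tr X^4$, put
\[
g(k)=|k|\sech^2(ck)\,\mathbf 1_{|k|\le1/2},\qquad H(\xi)=\int_0^1g(\xi-\eta)\,d\eta.
\]
The pairings $(12)(34)$ and $(14)(23)$ each contribute $\int_0^1H^2$. For the pairing $(13)(24)$, the four points $\xi$, $\xi-v_1$, $\xi-v_1-v_2$, $\xi-v_2$ span an interval of length $|v_1|+|v_2|\le1$. Its contribution is therefore
\[
\iint g(v_1)g(v_2)(1-|v_1|-|v_2|)\,dv_1\,dv_2=4G_1(G_1-2G_2).
\]
Now $\int_0^1H=D_1$ and $H(0)=H(1)$, while $H'(\xi)=g(\xi)-g(1-\xi)$ almost everywhere. Wirtinger's inequality for periodic functions gives
\[
\int_0^1H^2-D_1^2\le\frac1{4\pi^2}\int_0^1(H')^2=\frac1{2\pi^2}\int_0^{1/2}g^2
\le\frac1{2\pi^2c^3}\int_0^\infty x^2\sech^4x\,dx=\frac{\pi^2-6}{36\pi^2c^3}.
\]
The three pairings thus contribute at most $V+D_1^2$ in total.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lemupper}]
Let $x_i$ be the eigenvalues of $E$. For real $x$ we have $(x-1)_+\le|x|\,|x^2-x|$. By Lemma \ref{lemtraces}, $\|E\|_2^2=N+o(N)$ and $\|E^2-E\|_2^2=o(N)$. Hence
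\begin{equation}\label{PE}
\tr(PE)\le\tr P+\sum_i(x_i-1)_+\le\tr P+\|E\|_2\|E^2-E\|_2=\tr P+o(N).
\end{equation}

Consider the self-adjoint operator
\[
Q:=X^2+pX+qY-rE.
\]
Expanding its square and using Lemma \ref{lemtraces}, we get
\[
\|Q\|_2^2\le\big(V+D_1^2+p^2D_1+q^2D_2+r^2-2rD_1\big)N+o(N)=2q\delta N+o(N).
\]
The inequality $\|P-Q\|_2^2\ge0$ therefore gives
\begin{equation}\label{PQup}
\tr(PQ)\le\tfrac12\tr P+q\delta N+o(N).
\end{equation}
In the other direction, the square of $X-\frac12(q-p)I$ is positive semidefinite, so
\[
X^2+pX\ge qX-\tfrac14(q-p)^2I.
\]
Together with Lemma \ref{lemsmooth} and \eqref{PE}, this shows that
\begin{align*}
\tr(PQ)&\ge q\tr\big(P(E+X+Y)\big)-(q+r)\tr(PE)-\tfrac14(q-p)^2\tr P\\
&\ge q\tr(PA)-\big(q+r+\tfrac14(q-p)^2\big)\tr P+o(N).
\end{align*}
We compare this with \eqref{PQup} and divide by $q$. None of the error terms depends on $P$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm3}]
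Let $\sum'$ denote a sum over the zeros with $|\gamma|\le T$ and $a_\rho>3c$. It has $B_3/2$ terms. Applying Lemma \ref{lemupper} to the projection of Lemma \ref{lemP}, we obtain
\[
\Big(\kappa-\frac\tau w\Big)B_1+\Big(1-\frac\tau2\Big)B_2\le\delta N+\tau\sum\nolimits'j(a_\rho)+o(N).
\]
Since $0<\nu\le1-\tau/2$, we also have $\nu B_3\le(2-\tau)\sum'j(a_\rho)$. Adding the two inequalities gives
\[
\nu(B_1+B_2+B_3)\le\delta N+2\sum\nolimits'j(a_\rho)+o(N).
\]
If $a>3c\ge15$, then
\[
j(a)<\frac{a}{2c}+\frac12\le\frac{a+5}{10}\le2(a-14).
\]
By Lemma \ref{lemfar}, it follows that $2\sum'j(a_\rho)\le4\cdot10^{-6}N$ for large $T$. The numbers $B_i$ do not depend on $R$ or $\varepsilon$, so the theorem follows from \eqref{Bsplit}.
\end{proof}

\section{Proof of Lemma \ref{lemfar}}\label{sec4}

We use Littlewood's lemma with a mollifier, as in the classical density theorems. The mean value that we need is the case $\alpha=\beta=a/L$ of \cite[Lemma 3]{You10}, taken with a smooth majorant of the interval $[T/2,T]$ as in \cite[Section 2]{You10}.

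\begin{MM}
Fix a real number $a$, a number $0<\theta<1/2$, and a real polynomial $F$ with $F(0)=0$ and $F(1)=1$. Put
\[
M(s)=\sum_{n\le T^\theta}\frac{\mu(n)}{n^s}\,F\Big(1-\frac{\log n}{\theta L}\Big).
\]
Then, as $T\to\infty$,
\[
\frac2T\int_{T/2}^T\Big|\zeta\Big(\frac12+\frac aL+it\Big)M\Big(\frac12+it\Big)\Big|^2dt
\le1+\frac1\theta\int_0^1e^{-2av}\,dv\int_0^1\big(F'(u)-a\theta F(u)\big)^2du+o(1).
\]
\end{MM}

\begin{proof}[Proof of Lemma \ref{lemfar}]
Take $a=14$, $\theta=0.49$ and $b=a\theta$. For $F(u)=\sinh(bu)/\sinh b$ we have
\[
\int_0^1(F'-bF)^2\,du=\frac{2b}{e^{2b}-1}.
\]
With this function, the main term in \textbf{MMS} is less than
\[
1+\frac1{e^{13.72}-1}<1+1.11\cdot10^{-6}.
\]
Approximating in $C^1[0,1]$, we fix an admissible polynomial $F$ for which the main term is less than $1+1.2\cdot10^{-6}$.

Let $\sigma_0=1/2+14/L$ and $f(s)=\zeta(s)M(s-14/L)$. The second factor is a Dirichlet polynomial with bounded coefficients and constant term $1$. We apply Littlewood's lemma \cite[\S9.9]{Tit86}, with the usual bound $O(L)$ for the horizontal integrals \cite[\S9.4]{Tit86}, and then use the concavity of the logarithm. This gives
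\[
2\pi\sum_{T/2<\gamma\le T}(\beta-\sigma_0)_+\le\int_{T/2}^T\log|f(\sigma_0+it)|\,dt+O(L)
\le\big(1.2\cdot10^{-6}+o(1)\big)\frac T4 .
\]
Multiplying by $L/2\pi$, we find that
\[
\sum_{T/2<\gamma\le T}\big((\beta-\tfrac12)\log T-14\big)_+\le\big(0.6\cdot10^{-6}+o(1)\big)\frac{T\log T}{4\pi}.
\]

We use this with $T$ replaced by each $U=T/2^i$ with $i\ge0$ and $U\ge T/L^2$. For these $U$ we have $L/\log U=1+o(1)$ uniformly, and hence
\[
(a_\rho-14)_+\le(1+o(1))\big((\beta-\tfrac12)\log U-14\big)_++o(1).
\]
The zeros with $0<\gamma\le T/L^2$ contribute $O(T)$ trivially. Summing over $U$ and including the conjugate zeros, we obtain the bound $(0.6\cdot10^{-6}+o(1))N$.
\end{proof}

\section{Proof of Theorems \ref{thm1} and \ref{thm2} and Corollary \ref{cor1}}\label{sec5}

It remains to evaluate the constants for $c=5$ and $c=8$. We have
\[
\int_0^\infty u\sech^2u\,du=\log2,\qquad\int_0^\infty u^2\sech^2u\,du=\frac{\pi^2}{12},
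\]
and, for $x>0$,
\begin{align*}
\int_x^\infty u\sech^2u\,du&=\sum_{n\ge1}(-1)^{n-1}e^{-2nx}\Big(2x+\frac1n\Big),\\
\int_x^\infty u^2\sech^2u\,du&=\sum_{n\ge1}(-1)^{n-1}e^{-2nx}\Big(2x^2+\frac{2x}n+\frac1{n^2}\Big).
\end{align*}
Both series alternate with decreasing terms. Taking three terms at $x=c/2$ and $x=c$ gives the values below. In both tables of this section, the error is less than one unit in the last place shown.
\[
\begin{array}{c|ccccc}
c&G_1&G_2&D_1&D_2&V\\\hline
5&0.0261187&0.0055880&0.0410614&0.0012353&0.0034214\\
8&0.0107833&0.0015795&0.0184075&0.0000406&0.0007102
\end{array}
\]

For $0\le k\le1$, a direct calculation gives
\[
6\int_0^{1-k}\psi(\xi)\psi(\xi+k)\,d\xi=21-6k-55k^2+45k^3-5k^5.
\]
With $I_j=\int_0^cu^j\sech u\,du$, the definition \eqref{kappa} therefore becomes
\[
\kappa=\frac2{21}\Big(\frac{21I_0}{c}-\frac{6I_1}{c^2}-\frac{55I_2}{c^3}+\frac{45I_3}{c^4}-\frac{5I_5}{c^6}\Big).
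\]
Expanding $\sech u$ in exponentials, we have
\[
I_j=2\,j!\sum_{n\ge0}\frac{(-1)^n}{(2n+1)^{j+1}}-2\sum_{n\ge0}(-1)^n\int_c^\infty u^je^{-(2n+1)u}\,du .
\]
The first sum is a value of Dirichlet's beta function. The second alternates with decreasing terms, and two terms suffice. We find the following values.
\[
\begin{array}{c|ccccc|c}
c&I_0&I_1&I_2&I_3&I_5&\kappa\\\hline
5&1.55732&1.75108&3.37718&8.68705&91.8548&0.49815\\
8&1.57013&1.82589&3.82077&11.35877&193.7878&0.34867
\end{array}
\]

\begin{proof}[Proof of Theorem \ref{thm2}]
In Theorem \ref{thm3}, first take $c=5$, $w=4$ and $(p,q,r)=(0.12,\,1.56,\,0.034)$. Then $\tau<1.675$, $\delta<0.00227$ and $\kappa>0.498$, so that $\nu>0.07925$. Hence
\[
\limsup_{T\to\infty}\frac{B(T;5,4)}{N(T)}\le\frac{0.002274}{0.07925}<0.0287 .
\]
Next take $c=8$, $w=6$ and $(p,q,r)=(0.04,\,2,\,0.018)$. Then $\tau<1.74$, $\delta<0.000226$ and $\kappa>0.3486$, so that $\nu>0.0586$. Hence
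\[
\limsup_{T\to\infty}\frac{B(T;8,6)}{N(T)}\le\frac{0.00023}{0.0586}<0.00393 .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1} and Corollary \ref{cor1}]
Let $\rho$ be a zero of multiplicity $m$, with $0<\gamma\le T$, that is not counted by $B(T;c,w)$. Then $|a_\rho|\le c$ and $\gamma$ is not heavy, so $m<w$. If $\beta\ne1/2$, then $1-\overline\rho$ is a second zero of multiplicity $m$ on the same segment, so $2m<w$. The case $(c,w)=(5,4)$ of Theorem \ref{thm2} now gives Theorem \ref{thm1} and part (1) of the corollary. The case $(c,w)=(8,6)$ gives parts (2) and (3).
\end{proof}

\end{document}
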